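\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[a4paper,textwidth=14.5cm,top=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Id}{\mathbf{1}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\title{Regularity of Dirac operators with measurable coefficients, with applications to Sullivan's smoothability conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
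We study Dirac operators with bounded measurable leading coefficients on $n$-dimensional Lipschitz manifolds. By a Dirac operator we mean a symmetric first order operator on a Hermitian vector bundle whose square is the Laplacian up to lower order terms, which are controlled by a function in $L^q$ with $q>n$. No orientation, spin structure or cotangent structure is assumed. We prove that a Lipschitz manifold is smoothable if and only if it carries an essentially self-adjoint Dirac operator. For this notion of Dirac operator, this confirms a conjecture of Sullivan in every dimension, including four. On closed manifolds of dimension at least three, the Fredholm property is already sufficient. The result follows from a local regularity theorem: a measurable metric has a Dirac operator whose weak solutions are strong if and only if it is of class $W^{1,q}$ in suitable bi-Lipschitz coordinates. For the proof we recover a coframe from the operator, freeze the coefficients along a map of bounded length distortion, and show that this map cannot branch.
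\end{abstract}

\section{Introduction}

This paper answers the question of which Lipschitz manifolds carry a self-adjoint Dirac operator. Much of global analysis needs no smooth structure. Every topological manifold of dimension $n\neq4$ has Lipschitz charts \cite{Sul79}, the signature operator and its index theory exist in these charts \cite{Tel}, and so does Yang--Mills theory on Lipschitz four-manifolds \cite{DS}. Sullivan conjectured that the Dirac operator behaves differently, and that its existence, with its usual properties, forces a smooth structure \cite{Sul99}.

To make this precise one has to say what a Dirac operator is. We take the classical definition \cite[Chapter 3]{BGV}: a first order differential operator on a vector bundle whose square is of Laplace type. In a chart this reads
\begin{align*}
D=a^i\partial_i+b,\qquad D^2=-\Delta_g+\text{terms of lower order}.
\end{align*}
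We require that $D$ is symmetric. The metric $g$ and the matrices $a^i$ are only bounded and measurable, which is all that a Lipschitz change of coordinates preserves. Such operators exist on many non-smoothable manifolds. We show that essential self-adjointness is exactly what is missing. It implies that the harmonic functions of $g$ provide an atlas of class $W^{2,q}$, in which $g$ and $a^i$ are of class $W^{1,q}$.

There are two difficulties. First, the matrices $a^1(x),\dots,a^n(x)$ span a subspace $E_x$ which depends only measurably on $x$, so there is no candidate for the cotangent bundle. We prove that $x\mapsto E_x$ is of class $W^{1,q}$. For this we combine an algebraic rigidity property of the Clifford relations with an approximation of the coordinates by functions which have second derivatives in the sense of $D$. The outcome is an orthonormal coframe $\theta$ with $d\theta\in L^q$, and hence a Lipschitz map $\varphi$ with $d\varphi$ uniformly close to $\theta$.

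Second, the map $\varphi$ may branch, and the branch set need not have any conical structure. Since the coefficients are discontinuous, we cannot freeze them at a point. Instead we compare $D$ with the pull-back under $\varphi$ of a constant Dirac operator. A perturbation argument transfers regularity to this frozen operator. It follows that its harmonic functions are locally functions of $\varphi$, and the Green function then shows that $\varphi$ is locally injective.
\\

\noindent\textbf{Literature overview:} Sullivan \cite{Sul95} introduced cotangent structures, that is, Lipschitz vector bundles whose sections are identified with Whitney flat forms. He attached to them the maps $\varphi$ above and proved smoothability when their local degree is one. Heinonen and Sullivan \cite{HS} extended the construction to metric spaces. Heinonen and Keith \cite{HK} proved that an oriented Lipschitz manifold is smoothable if and only if it has a cotangent structure with frames in $H^{1,2}$; see \cite{HKi} for the underlying invertibility theorem. We use Sullivan's idea of integrating the coframe, but we assume neither a cotangent structure nor Sobolev regularity of the leading coefficients.

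On cones, self-adjointness of the Dirac operator is decided by the spectrum of the link, by work of Chou \cite{Chou}. In particular it fails at the simplest branch points. Dirac operators of metrics which are given with Sobolev regularity on a smooth manifold are treated in \cite{BC,CHS}; our regularity theorem is a converse to this theory. Harmonic coordinates as a source of optimal regularity go back to \cite{DK}, among others. The recent preprint \cite{Pre} concerns Sullivan's conjecture for spin Dirac operators. We have not been able to consult its text, so we cannot compare results in detail. In particular, we claim no priority for the special case in Corollary \ref{cor:cot} or for the examples in Remark \ref{rem:sharp}.
\\

\noindent The main contributions are:
\begin{itemize}
\item smoothability of Lipschitz manifolds with an essentially self-adjoint or Fredholm Dirac operator, on an arbitrary vector bundle;
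\item a characterization, without loss of regularity, of the measurable metrics which become $W^{1,q}$ after a bi-Lipschitz change of coordinates;
\item the construction of the cotangent bundle from the operator alone;
\item a necessary and sufficient analytic condition for the absence of branching.
\end{itemize}

Section \ref{sec:setting} contains the assumptions and Section \ref{sec:main} the results. In Section \ref{sec:est} we prove the perturbation lemma and the basic estimates. The coframe is constructed in Section \ref{sec:frame}, and branching is treated in Section \ref{sec:branch}. The main theorems are proved in Section \ref{sec:proofs}. Appendix \ref{sec:aux} states the classical results that we use.

\subsection{Notations}

Throughout, $n\geq2$, $q\in(n,\infty)$ and $\delta:=1-\frac nq$. We sum over indices which are repeated in upper and lower position. We write $H^1=W^{1,2}$, and the index $c$ means compact support. On $\C^{N\times N}$ we use the inner product $\langle A,B\rangle=N^{-1}\mathrm{tr}(B^*A)$, and $\Id$ is the unit matrix. We put $[A,B]=AB-BA$ and $\{A,B\}=AB+BA$. Skew-Hermitian matrices $e_1,\dots,e_n$ with $\{e_j,e_k\}=-2\delta_{jk}\Id$ are called \emph{Clifford generators}. Euclidean balls are denoted by $B_r$. The H\"older and Sobolev inequalities give
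\begin{align}\label{eq:sob}
\|V\psi\|_{L^2}\le Cr^\delta\|V\|_{L^q}\|\nabla\psi\|_{L^2}\qquad\text{for }\psi\in H^1_0(B_r).
\end{align}

\section{Dirac operators on Lipschitz manifolds}\label{sec:setting}

Let $M$ be a second countable $n$-manifold without boundary, with a maximal atlas whose transition maps are locally bi-Lipschitz. A smooth structure is \emph{compatible} if its charts belong to this atlas, and $M$ is \emph{smoothable} if such a structure exists.

A \emph{metric} $g$ is a measurable Riemannian metric such that $(g_{ij})$ and its inverse $(g^{ij})$ are locally bounded in charts. We set
\begin{align*}
\rho:=\sqrt{\det(g_{ij})},\qquad d\mu:=\rho\,dx,\qquad Lf:=-\rho^{-1}\partial_i(\rho g^{ij}\partial_jf),
\end{align*}
and, in a chart, $\E(\psi,\xi):=\int g^{ij}\langle\partial_i\psi,\partial_j\xi\rangle\,d\mu$. A function $f\in H^1_\loc$ is \emph{harmonic} if $Lf=0$.

Let $S\to M$ be a Hermitian vector bundle of rank $N\ge1$ with unitary transition functions in $W^{1,q}_\loc$. This includes all Lipschitz bundles. Sections of class $H^1_\loc$ are well defined by \eqref{eq:sob}.

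\subsection{Assumptions on the operator}

A \emph{Dirac operator} for $g$ is an operator $D:H^1_\loc(M,S)\to L^2_\loc(M,S)$ with the following properties.
\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} In charts and unitary trivializations, $D\psi=a^i\partial_i\psi+b\psi$, where $b\in L^q_\loc$ and the $a^i$ are measurable and skew-Hermitian with $\{a^i,a^j\}=-2g^{ij}\Id$.
\item\label{D2} $D$ is symmetric on $H^1_c(M,S)$ with respect to $\mu$.
\item\label{D3} $D^2$ is of Laplace type: in charts and unitary trivializations there is $V_0\in L^q_\loc$ such that for all $\psi,\xi\in H^1_c$
\begin{align*}
\Big|\int\langle D\psi,D\xi\rangle\,d\mu-\E(\psi,\xi)\Big|\le\int V_0\big(|\nabla\psi||\xi|+|\psi||\nabla\xi|\big)+V_0^2|\psi||\xi|\,dx.
\end{align*}
\end{enumerate}
These conditions are invariant under changes of chart and trivialization. Essential self-adjointness always refers to the domain $H^1_c(M,S)$.

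We write $c(\alpha):=\alpha_ia^i$ for a real covector $\alpha$. Then $\re\langle c(\alpha),c(\beta)\rangle=g(\alpha,\beta)$.

\begin{definition}
Let $W\subset M$ be open and $\psi,F\in L^2_\loc(W,S)$. We say that $D\psi=F$ weakly if $\int\langle\psi,D\xi\rangle\,d\mu=\int\langle F,\xi\rangle\,d\mu$ for all $\xi\in H^1_c(W,S)$. We call $D$ \emph{regular} on $W$ if every such $\psi$ belongs to $H^1_\loc(W,S)$.
\end{definition}

For a Lipschitz function $\chi$ we have $D(\chi\psi)=\chi D\psi+c(d\chi)\psi$. Hence regularity is a local property, and there is a largest open set on which $D$ is regular. Its complement is the \emph{singular set} $\Sing(D)$.

\subsection{Cotangent structures}\label{sec:cot}

We recall the setting of \cite{Sul95,HK}, which gives a class of examples. A form is \emph{flat} if it and its exterior derivative are locally bounded. A \emph{cotangent structure} on an oriented $M$ is an oriented Lipschitz bundle $E$ of rank $n$, together with a map from its Lipschitz sections to flat $1$-forms which is linear over Lipschitz functions. Oriented local frames must be sent to forms $\theta^1,\dots,\theta^n$ with $\det(\theta^k_j)$ locally bounded below by a positive constant.

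Radial integration of $\theta$ from a point $p$ gives a Lipschitz map $\varphi_p$ with $|d\varphi_p-\theta|\le C|x-p|$. The \emph{local degree} at $p$ is that of $\varphi_p$. It equals one exactly when $\varphi_p$ is injective near $p$.

A Lipschitz fibre metric on $E$ defines a metric $g$. Let $S$ be a Lipschitz Hermitian Clifford module over $E$, for example $\Lambda E\otimes\C$ or a spinor bundle. An operator satisfying \ref{D1} and \ref{D2} is \emph{associated} with the structure if $c$ is the given Clifford multiplication.

\section{Main results}\label{sec:main}

\subsection{Regularity of the coefficients and of the metric}

\begin{theorem}\label{thm:local}
Let $D$ be a Dirac operator and $p\in M$. The following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $p\notin\Sing(D)$.
\item There is a chart around $p$ in which the $a^i$ are continuous.
\item There is a chart around $p$ with harmonic coordinate functions in which $a^i$ and $g_{ij}$ belong to $W^{1,q}_\loc$.
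\end{enumerate}
The transition maps between charts as in (iii) belong to $W^{2,q}_\loc\subset C^{1,\delta}_\loc$.
\end{theorem}

\begin{theorem}\label{thm:metric}
A metric $g$ has a Dirac operator with empty singular set if and only if $M$ has a compatible smooth structure in which $g\in W^{1,q}_\loc$. This structure is determined by $g$ up to diffeomorphism.
\end{theorem}

\subsection{Smoothability}

\begin{theorem}\label{thm:sullivan}\
\begin{enumerate}[label=(\alph*)]
\item An essentially self-adjoint Dirac operator has empty singular set. A Lipschitz manifold is smoothable if and only if it carries an essentially self-adjoint Dirac operator for some metric.
\item Let $M$ be compact, $n\ge3$, and let $D$ be a Dirac operator. Then $\Sing(D)=\emptyset$, essential self-adjointness of $D$, and the Fredholm property of $D:H^1(M,S)\to L^2(M,S)$ are equivalent. They hold as soon as the range of this map has finite codimension.
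\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:cot}
Every cotangent structure has associated operators, and they are Dirac operators. Their singular set is the set of points where the local degree is not one.
\end{corollary}

\begin{remark}\label{rem:sharp}
The following examples are not used in the proofs. Let $M^8$ be the parallelizable $E_8$-plumbing, closed by the cone over its boundary $\Sigma$. This is a piecewise linear manifold without any smooth structure \cite{KM}.
\begin{enumerate}[label=(\roman*)]
\item Self-adjointness cannot be omitted. By \cite{Al}, $M^8$ is a piecewise linear branched cover of the sphere. Pulling back the cotangent bundle gives a cotangent structure, and hence a Dirac operator.
\item The exponent $q$ cannot be taken below $n$. The manifold $\Sigma$ arises from $S^7$ by surgeries of codimension four, so it has a metric of positive scalar curvature \cite{GL}. After scaling, its Dirac spectrum avoids $[-1,1]$. The spin Dirac operator of a corresponding conical metric on $M^8$ is essentially self-adjoint \cite{Chou}. In a global orthonormal frame which is radially parallel on the cone, $|b|$ and $V_0$ are bounded by $C/r$, where $r$ is the distance to the tip. This function lies in $L^s$ for all $s<8$.
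\end{enumerate}
We do not treat the borderline case $q=n$, or manifolds which are only quasiconformal.
\end{remark}

\section{Perturbation of the coefficients and basic estimates}\label{sec:est}

In Sections \ref{sec:est}--\ref{sec:branch} we work in a ball $U$ which is compactly contained in a chart over which $S$ is trivial. Constants $C$ depend only on $n,N,q$ and the ellipticity constants of $g$ on $U$, and $O(t)$ is a quantity of norm at most $Ct$. We put
\begin{align*}
D_0:=a^i\partial_i,\qquad a^{ij}:=\tfrac12[a^i,a^j],\qquad\text{so that}\quad a^ia^j=-g^{ij}\Id+a^{ij}.
\end{align*}
Operators act on matrix valued functions column by column.

\begin{lemma}\label{lem:structure}
The distributions $\partial_i(\rho a^i)$ and $\partial_i(\rho a^{ij})$ belong to $L^q(U)$. For $\psi\in H^1_\loc$ and $\xi\in H^1_c$ we have
\begin{align}\label{eq:lich}
\int\langle D_0\psi,D_0\xi\rangle\,d\mu=\E(\psi,\xi)-\int\langle\partial_i(\rho a^{ij})\psi,\partial_j\xi\rangle\,dx.
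\end{align}
Conversely, \ref{D1} and $\partial_i(\rho a^{ij})\in L^q_\loc$ imply \ref{D3}.
\end{lemma}

\begin{proof}
Taking $\psi$ constant on $\supp\xi$ in \ref{D2} gives $\partial_i(\rho a^i)=\rho(b-b^*)$. By \ref{D1},
\begin{align*}
\int\langle D_0\psi,D_0\xi\rangle\,d\mu-\E(\psi,\xi)=\int\langle\rho a^{ij}\partial_i\psi,\partial_j\xi\rangle\,dx=:\mathcal B(\psi,\xi).
\end{align*}
So $\mathcal B$ obeys the bound in \ref{D3} with $V_1:=V_0+C|b|$. Let $\eta\in C_c^\infty(U)$ and let $s,s'\in\C^N$ be unit vectors. Take a partition of unity $(\chi_k)$ with bounded overlap, $\supp\chi_k\subset B_\varepsilon(x_k)$ and $|\nabla\chi_k|\le C/\varepsilon$. Then
\begin{align*}
\int\langle\rho a^{ij}s,s'\rangle\partial_j\eta\,dx=\sum_k\mathcal B\big((x^i-x_k^i)s,\chi_k\eta s'\big).
\end{align*}
As $\varepsilon\to0$, the right-hand side is bounded by $C\int V_1|\eta|\,dx+o(1)$. Hence $|\partial_j(\rho a^{ij})|\le CV_1$.

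For smooth $\psi,\xi$, formula \eqref{eq:lich} follows by integration by parts, since $a^{ij}\partial_i\partial_j\xi=0$. It extends by density and \eqref{eq:sob}. The same computation gives the converse statement.
\end{proof}

From now on we set
\begin{align*}
V:=1+|b|+|\partial_i(\rho a^i)|+\sum_j|\partial_i(\rho a^{ij})|,\qquad\kappa(r):=r^\delta\|V\|_{L^q(U)}.
\end{align*}
A ball $B_r\subset U$ is \emph{small} if $\kappa(r)$ is below a suitable constant $1/C\le1$. By \eqref{eq:sob} and \eqref{eq:lich}, on small balls we have the Korn-type inequality
\begin{align}\label{eq:korn}
\|\nabla\psi\|_{L^2}\le C\|D\psi\|_{L^2}\qquad\text{for }\psi\in H^1_0(B_r).
\end{align}
The weak equation $D\psi=F$ takes the form
\begin{align}\label{eq:weak}
\partial_i(\rho a^i\psi)+\rho b^*\psi=\rho F.
\end{align}
The next lemma is a local version of the Kato--Rellich theorem. The operator $G$ in its proof is the classical self-adjoint extension of a bounded inverse, cf.\ \cite{Cal}.

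\begin{lemma}\label{lem:pert}
There is $\varepsilon_0=1/C$ with the following property. Let $D$ be regular on $W\subset U$, and let $A^i$ be matrix fields on $W$ with $|A^i-\rho a^i|\le\varepsilon_0$ and $\partial_iA^i\in L^q(W)$. Suppose that $\psi\in L^2_\loc(W)$ is vector or matrix valued, and that $\partial_i(A^i\psi)$ is a function with
\begin{align*}
|\partial_i(A^i\psi)|\le F+V'|\psi|,\qquad F\in L^2_\loc(W),\quad V'\in L^q(W).
\end{align*}
Then $\psi\in H^1_\loc(W)$.
\end{lemma}

\begin{proof}
Fix a small ball $B_r\Subset W$ around a given point. Let $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2(B_r,\mu)$. Choose cut-off functions $\chi\in C_c^\infty(B_r)$ and $\zeta\in C_c^\infty(B_{r/2})$, equal to one on $B_{r/2}$ and $B_{r/4}$ respectively, with gradients bounded by $C/r$.

\emph{Step 1: a self-adjoint right inverse.} Let $T$ be the restriction of $D$ to $H^1_0(B_r)$. By \eqref{eq:korn} it is injective with closed range. Let $P$ be the orthogonal projection onto this range and $R:=T^{-1}P$, so that $\|R\|\le Cr$. The symmetry of $T$ shows that $PR$ is self-adjoint and that $R^*T\xi=P\xi$. Thus
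\begin{align*}
G:=R+R^*-PR
\end{align*}
is self-adjoint, $\|G\|\le Cr$, and $GT\xi=\xi$. It follows that $D(Gh)=h$ weakly for each $h\in L^2(B_r)$. By regularity $Gh\in H^1_\loc(B_r)$, and \eqref{eq:korn} gives
\begin{align}\label{eq:G}
\|\nabla(\chi Gh)\|\le C\|h\|.
\end{align}

\emph{Step 2: the perturbation.} Multiplying $\psi$ by a cut-off function changes only $F$, so we may assume $\supp\psi\subset B_{r/4}$. Put $k^i:=\rho a^i-A^i$. By assumption,
\begin{align}\label{eq:perteq}
\partial_i(\rho a^i\psi)+\rho b^*\psi=\partial_i(k^i\psi)+\rho Z\psi+\rho F_1.
\end{align}
Here $F_1\in L^2$ is supported in $B_{r/4}$, and $Z$ is a measurable field of linear maps with $|Z|\le C(V+V')$. Define an operator $K$ and its formal adjoint by
\begin{align*}
K\xi:=\rho^{-1}\partial_i(\zeta k^i\xi)+\zeta Z\xi,\qquad K^\dagger\xi:=-\rho^{-1}\zeta(k^i)^*\partial_i\xi+\zeta Z^*\xi.
\end{align*}
Both depend only on $\chi\xi$. By \eqref{eq:sob}, \eqref{eq:G} and the Poincar\'e inequality,
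\begin{align*}
\|KG\|+\|K^\dagger G\|\le C\varepsilon_0+Cr^\delta\big\|V+V'+|\partial_iA^i|\big\|_{L^q(W)}.
\end{align*}
We choose $\varepsilon_0$ and $r$ so that this is at most $\frac12$.

Let $h:=(1-KG)^{-1}F_1$. For $h'\in L^2(B_r)$ we test \eqref{eq:perteq} with $\chi Gh'\in H^1_c$ and obtain
\begin{align*}
\big(\psi,(1-K^\dagger G)h'\big)=(F_1,Gh')=(h-KGh,Gh')=\big(Gh,(1-K^\dagger G)h'\big).
\end{align*}
Since $1-K^\dagger G$ is onto, $\psi=Gh\in H^1_\loc(B_r)$.
\end{proof}

We apply this to differentials of scalar functions.

\begin{lemma}\label{lem:scalar}
Let $D$ be regular on a small ball $B_r$. Let $\lambda\ge0$, let $f_0$ be Lipschitz, and let $f\in H^1(B_r)$ be a real solution of $Lf=F:=\lambda(f_0-f)$. Then $u:=c(df)$ belongs to $H^1_\loc(B_r)$, and
\begin{align}\label{eq:Du}
D_0u=F\Id+m^j\partial_jf,\qquad|m^j|\le CV,
\end{align}
where the $m^j$ do not depend on $f$. For matrix valued $\Psi\in H^1_c(B_r)$,
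\begin{align}\label{eq:Eu}
\E(u,\Psi)=\lambda\int\langle c(df_0)-u,\Psi\rangle\,d\mu+\int\langle R^j,\partial_j\Psi\rangle+\langle R^0,\Psi\rangle\,dx,
\end{align}
where $|R^j|\le CV|u|$ for $1\le j\le n$ and $|R^0|\le CV|F|$. Moreover, with $C$ independent of $\lambda$,
\begin{align}\label{eq:sup}
\|u\|_{L^\infty(B_{r/2})}\le C\big(\|\nabla f_0\|_{L^\infty(B_r)}+r^{-n/2}\|u\|_{L^2(B_r)}\big).
\end{align}
\end{lemma}

\begin{proof}
Mollifying $f$ shows that $\partial_i(\rho a^{ij}\partial_jf)=\partial_i(\rho a^{ij})\partial_jf$. Hence
\begin{align*}
\partial_i(\rho a^iu)=\rho F\Id+\partial_i(\rho a^{ij})\partial_jf.
\end{align*}
Since $|u|=|df|_g$, Lemma \ref{lem:pert} with $A^i=\rho a^i$ gives $u\in H^1_\loc$, and \eqref{eq:Du} follows. We insert \eqref{eq:Du} into \eqref{eq:lich} and use
\begin{align*}
\int\langle F\Id,D_0\Psi\rangle\,d\mu=\int\langle\rho\,c(dF)+F\,\partial_i(\rho a^i),\Psi\rangle\,dx.
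\end{align*}
This gives \eqref{eq:Eu}.

For \eqref{eq:sup} let $v:=|u|$, $l>\|c(df_0)\|_{L^\infty}$ and $t:=(1-l/v)_+$. We take $\Psi=\chi^2tu$ with a cut-off function $0\le\chi\le1$, and consider the real part of \eqref{eq:Eu}. The term containing $\lambda$ is non-positive. On $\{v>l\}$ we have
\begin{align*}
Y:=\re g^{ij}\langle\partial_iu,\partial_j(tu)\rangle=t|\nabla u|_g^2+(1-t)|\nabla v|_g^2.
\end{align*}
Each of $|\nabla v|$, $t|\nabla u|$ and $|\nabla(tu)|$ is therefore at most $C\sqrt Y$ on this set. Further, $|tu|=(v-l)_+$, and $|F|\le C(|\nabla u|+Vv)$ by \eqref{eq:Du}. Young's inequality yields
\begin{align*}
\int_{\{v>l\}}\chi^2Y\,dx\le C\int|\nabla\chi|^2(v-l)_+^2\,dx+C\int_{\{v>l\}}\chi^2V^2v^2\,dx.
\end{align*}
In the last integral we use $v^2\le2(v-l)^2+2l^2$. The first part is absorbed by \eqref{eq:sob}, and the second is estimated by H\"older's inequality and $\|V\|_{L^q}\le r^{-\delta}$. We arrive at the hypothesis of Lemma \ref{lem:DG}, which gives \eqref{eq:sup}.
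\end{proof}

\section{Construction of a coframe}\label{sec:frame}

\subsection{Rigidity of the Clifford relations}

In the next lemma, $T_{ij}$ plays the role of the $i$-th derivative of $c(df^j)$. The conclusion says that it comes from a symmetric Hessian, up to a controlled error.

\begin{lemma}\label{lem:cliff}
Let $c_1,\dots,c_n$ be Clifford generators and $\eta\ge0$. Suppose that the matrices $T_{ij}$ satisfy, for all $i,j,k$,
\begin{align*}
\{T_{ij},c_k\}+\{T_{ik},c_j\}=s_{ijk}\Id\ \text{ with }s_{ijk}\in\R,\qquad\mathrm{dist}\Big(\sum_ic_iT_{ij},\R\Id\Big)\le\eta.
\end{align*}
Then there are real numbers $H_{ijk}=H_{kji}$ with $T_{ij}=\sum_kH_{ijk}c_k+O(\eta)$.
\end{lemma}

\begin{proof}
The maps $\sigma_jX:=c_jXc_j^{-1}$ are commuting unitary involutions. Hence $\C^{N\times N}$ is the orthogonal sum of the spaces $\M_I$, $I\subset\{1,\dots,n\}$, of matrices which anticommute with $c_j$ for $j\in I$ and commute with $c_j$ for $j\notin I$. We write $X^I$ for the components of $X$. Each product of generators lies in one of these spaces. Let $\mathcal Q$ and $\mathcal C$ be the real spans of all products $c_kc_l$ and $c_kc_lc_m$, respectively, with repetitions allowed.

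The matrices $T'_{ij}:=T_{ij}+\frac14\sum_ks_{ijk}c_k$ satisfy $\{T'_{ij},c_k\}+\{T'_{ik},c_j\}=0$. For $Y_{ij}:=T'_{ij}c_j^{-1}$ this means
\begin{align*}
\sigma_jY_{ij}=-Y_{ij},\qquad(1-\sigma_k)Y_{ij}=(1-\sigma_j)Y_{ik}.
\end{align*}
So $Y_{ij}^I=0$ for $j\notin I$, and $Y^I_{ij}$ is the same for all $j\in I$. Define $A_i^\emptyset:=0$ and $A_i^I:=\frac12Y^I_{ij}$ for $j\in I$. Then $(1-\sigma_j)A_i=Y_{ij}$, that is, $T'_{ij}=[A_i,c_j]$.

With $Z:=\sum_ic_iA_i$, the second hypothesis gives
\begin{align}\label{eq:Z}
\{Z,c_j\}+2A_j=\sum_ic_iT'_{ij}\in\mathcal Q+O(\eta).
\end{align}
We multiply by $c_j$ from the left and sum over $j$. The matrix $c_j\{Z^I,c_j\}$ is $-2Z^I$ for $j\notin I$ and zero otherwise. Therefore
\begin{align*}
\sum_I2\big(1-n+|I|\big)Z^I\in\mathcal C+O(\eta).
\end{align*}
Taking components shows that $Z\in\bigoplus_{|I|=n-1}\M_I+\mathcal C+O(\eta)$.

If $|I|=n-1$, then $\{\M_I,c_j\}\subset\M_\emptyset$. Indeed, the anticommutator vanishes for $j\in I$, while $c_j\in\M_I$ for the remaining index. Also $\{\mathcal C,c_j\}\subset\mathcal Q$. Thus \eqref{eq:Z} gives $A_j\in\M_\emptyset+\mathcal Q+O(\eta)$. Since $[\M_\emptyset,c_j]=0$ and $[\mathcal Q,c_j]\subset\mathrm{span}_\R\{c_k\}$, we obtain $T_{ij}=\sum_kH_{ijk}c_k+O(\eta)$ with real $H_{ijk}$.

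Finally, $\Id$ and the products $c_ic_k\in\M_{\{i,k\}}$, $i<k$, are orthonormal. So the second hypothesis gives $H_{ijk}-H_{kji}=O(\eta)$, and we may symmetrize.
\end{proof}

\subsection{Sobolev regularity of the cotangent spaces}

We extend $c$ to forms by letting $c(\alpha^1\wedge\dots\wedge\alpha^k)$ be the signed average of the products of the $c(\alpha^m)$ over all orderings. Let $\vol:=\rho\,dx^1\wedge\dots\wedge dx^n$, and put
\begin{align*}
\gamma_j:=g_{jl}a^l,\qquad\Gamma:=c(\vol).
\end{align*}
The matrix $\Gamma$ is unitary. In an orthonormal basis one checks that, for a $k$-form $\omega$,
\begin{align}\label{eq:cl}
c(dx^i\wedge\omega)=\tfrac12\big(a^ic(\omega)+(-1)^kc(\omega)a^i\big),\qquad c(\iota_{\partial_j}\vol)=-\gamma_j\Gamma.
\end{align}
Let $\Pi(x)$ be the orthogonal projection, with respect to $\re\langle\cdot,\cdot\rangle$, of $\C^{N\times N}$ onto $E_x:=\mathrm{span}_\R\{a^i(x)\}$. Since $(a^j)$ and $(\gamma_j)$ are dual bases of $E_x$, we have $\Pi X=\re\langle\gamma_j,X\rangle a^j$.

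\begin{proposition}\label{prop:bundle}
If $D$ is regular on $W\subset U$, then the distributions $\nabla\Gamma$, $\nabla\Pi$ and $\partial_l\gamma_j-\partial_j\gamma_l$ are functions on $W$, and
\begin{align}\label{eq:bundle}
|\nabla\Gamma|+|\nabla\Pi|+|\partial_l\gamma_j-\partial_j\gamma_l|\le CV.
\end{align}
\end{proposition}

\begin{proof}
It is enough to prove this on $B_{r/2}$ for each small ball $B_r\subset W$.

\emph{Step 1: approximation of the coordinates.} Let $f^j_\lambda$ minimize $\E(f,f)+\lambda\|f-x^j\|^2_{L^2(\mu)}$ over $x^j+H^1_0(B_r)$. Comparison with $x^j$ shows that the minimum is at most $\E(x^j,x^j)$. So, as $\lambda\to\infty$, we have $f^j_\lambda\to x^j$ in $L^2$ and weakly in $H^1$, and the energies converge. Hence the convergence is strong in $H^1$. We pass to a sequence along which the gradients converge almost everywhere. Since $Lf^j_\lambda=\lambda(x^j-f^j_\lambda)$, Lemma \ref{lem:scalar} shows that $c(df^j_\lambda)\in H^1(B_{r/2})$, and that the gradients $\nabla f^j_\lambda$ are uniformly bounded on $B_{r/2}$.

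Let $\mathcal F$ be the real span of these countably many functions. We choose representatives of $df$ and $\partial_kc(df)$ which are linear in $f\in\mathcal F$. For almost every $x$, the covectors $df(x)$, $f\in\mathcal F$, fill the cotangent space.

\emph{Step 2: symmetric second derivatives.} We claim that for almost every $x\in B_{r/2}$ and all $f\in\mathcal F$ there are covectors $\beta_1,\dots,\beta_n$ such that, at $x$,
\begin{align}\label{eq:hess}
\partial_kc(df)=c(\beta_k)+O(V|df|),\qquad dx^k\wedge\beta_k=0.
\end{align}
Suppose first that $|df(x)|_g=1$. Choose $f^1=f,f^2,\dots,f^n\in\mathcal F$ with orthonormal differentials at $x$. Let $c_j:=c(df^j)(x)$, and let $T_{ij}$ be the derivative of $c(df^j)$ at $x$ along the $i$-th vector of the dual basis. Differentiating $\{c(df^j),c(df^k)\}\in\R\Id$ gives the first hypothesis of Lemma \ref{lem:cliff}. Equation \eqref{eq:Du} gives the second with $\eta=CV(x)$. The conclusion for $j=1$ is \eqref{eq:hess}. By homogeneity, \eqref{eq:hess} holds whenever $df(x)\ne0$. If $df(x)=0$, apply it to $f+sf'$ with $df'(x)\ne0$ and let $s\to0$.

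\emph{Step 3: $\Gamma$ and $\gamma$.} Let $0\le k\le n-1$, $f^1,\dots,f^k\in\mathcal F$ and $\omega:=df^1\wedge\dots\wedge df^k$. The matrix $c(\omega)$ is a polynomial in the $c(df^m)$, so it lies in $H^1\cap L^\infty$. By \eqref{eq:hess},
\begin{align*}
\partial_ic(\omega)=c(\omega_i)+O\Big(V\prod_m|df^m|\Big),\qquad\omega_i:=\sum_mdf^1\wedge\dots\wedge\beta^m_i\wedge\dots\wedge df^k,
\end{align*}
and $dx^i\wedge\omega_i=0$. The first identity in \eqref{eq:cl} and the product rule now give
\begin{align*}
\big|\partial_i\big(\rho\,c(dx^i\wedge\omega)\big)\big|\le CV\prod_m|df^m|.
\end{align*}
We take $f^m=f^{j_m}_\lambda$ and let $\lambda\to\infty$. By dominated convergence,
\begin{align*}
\big|\partial_i\big(\rho\,c(dx^i\wedge dx^{j_1}\wedge\dots\wedge dx^{j_k})\big)\big|\le CV.
\end{align*}
For $k=n-1$ this says $|\nabla\Gamma|\le CV$. For $k=n-2$, with the indices $j$ and $l$ omitted, it says $|\partial_l(\gamma_j\Gamma)-\partial_j(\gamma_l\Gamma)|\le CV$, by \eqref{eq:cl}. Multiplication by $\Gamma^*\in W^{1,q}$ gives the bound for $\partial_l\gamma_j-\partial_j\gamma_l$.

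\emph{Step 4: $\Pi$.} Fix a constant matrix $X$ with $|X|=1$ and let $\alpha_j:=\re\langle\gamma_j,X\rangle$. Then $\Pi X=c(\alpha)$. Step 3 gives $d\alpha=O(V)$, and $\partial_i(\rho g^{ij}\alpha_j)=\re\langle\partial_i(\rho a^i),X\rangle=O(V)$. Mollifying $\alpha$ in the term containing $a^{ij}$, we find
\begin{align*}
\partial_i\big(\rho a^ic(\alpha)\big)=-\partial_i(\rho g^{ij}\alpha_j)\Id+\partial_i(\rho a^{ij})\alpha_j+\tfrac12\rho a^{ij}(\partial_i\alpha_j-\partial_j\alpha_i)\in L^2.
\end{align*}
Thus $\Pi\in H^1_\loc$ by Lemma \ref{lem:pert}. We may now differentiate $\Pi c(df)=c(df)$ for $f\in\mathcal F$. By \eqref{eq:hess},
\begin{align*}
(\partial_k\Pi)c(df)=(1-\Pi)\partial_kc(df)=O(V|df|).
\end{align*}
Hence $(\partial_k\Pi)\Pi=O(V)$. Its transpose is $\Pi\,\partial_k\Pi$, and the sum of the two is $\partial_k\Pi$.
\end{proof}

\begin{corollary}\label{cor:frame}
Suppose that $D$ is regular on a punctured neighborhood of $p\in U$. Then there are constant Clifford generators $e_k$ and, near $p$, a positively oriented orthonormal coframe $\theta^k$ such that for all sufficiently small $r$
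\begin{align}\label{eq:frame}
|d\theta^k|+|\partial_i(\rho g^{ij}\theta^k_j)|\le CV,\qquad|c(\theta^k)-e_k|\le C\kappa(r)\qquad\text{on }B_r(p).
\end{align}
Further, there is a Lipschitz map $\varphi:B_r(p)\to\R^n$ with $|d\varphi^k-\theta^k|\le C\kappa(r)$.
\end{corollary}

\begin{proof}
The functions $\Gamma,\Pi,\gamma_j$ are bounded and $n\ge2$. So a cut-off argument extends \eqref{eq:bundle} across $p$, and $\Gamma,\Pi$ have continuous representatives. Every orthonormal basis of the range of $\Pi(x)$ consists of Clifford generators. This holds for almost every $x$, and by continuity for all $x$.

Let $(e_k)$ be such a basis at $p$, and let $c_k(x)$ arise from $\Pi(x)e_k$ by the Gram--Schmidt process. Then $|\nabla c_k|\le CV$ near $p$. The forms $\theta^k:=\re\langle\gamma_j,c_k\rangle dx^j$ satisfy $c(\theta^k)=c_k$, so they are orthonormal. The product rule and Morrey's inequality give \eqref{eq:frame}.

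Almost everywhere we have $c_1\cdots c_n=\pm\Gamma$, where the sign is the orientation of $\theta$. Both $c_1\cdots c_n$ and $\Gamma$ are continuous, so the sign is constant near $p$. We make it positive by changing the sign of $e_1$ if necessary. The map $\varphi$ is given by Lemma \ref{lem:poincare}.
\end{proof}

\section{Frozen coefficients and absence of branching}\label{sec:branch}

\begin{proposition}\label{prop:branch}
There is $\varepsilon_1=1/C$ with the following property. Let $W\subset U$ be open, let $e_k$ be constant Clifford generators, and let $\varphi:W\to\R^n$ be Lipschitz with
\begin{align*}
\det\nabla\varphi>0,\qquad|c(d\varphi^k)-e_k|\le\varepsilon_1\qquad\text{almost everywhere.}
\end{align*}
Then a point $p\in W$ lies outside $\Sing(D)$ if and only if $\varphi$ is injective near $p$. In this case $\varphi$ is bi-Lipschitz near $p$.
\end{proposition}

\begin{proof}
We have $g(d\varphi^k,d\varphi^l)=\delta^{kl}+O(\varepsilon_1)$. Hence $|\nabla\varphi|+|(\nabla\varphi)^{-1}|\le C$ and $J:=\det\nabla\varphi=\rho+O(\varepsilon_1)$. Let $X_k=X^i_k\partial_i$ be the frame dual to $(d\varphi^k)$, and let $d\nu:=J\,dx$. Wedge products of the $d\varphi^l$ are weakly closed. For $n-1$ and $n-2$ factors this gives
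\begin{align}\label{eq:piola}
\int(X_kf)\eta\,d\nu=-\int fX_k\eta\,d\nu,\qquad\int X_jf\,X_k\eta\,d\nu=\int X_kf\,X_j\eta\,d\nu
\end{align}
for all $f\in H^1_\loc(W)$ and $\eta\in H^1_c(W)$.

\emph{Step 1: injectivity implies regularity.} Let $\varphi$ be injective on a ball $B$ around $p$. By invariance of domain it is a homeomorphism onto an open set. For $\eta\in C_c^\infty(\varphi(B))$, the area formula and \eqref{eq:piola} give
\begin{align*}
\Big|\int(\varphi^{-1})^i\,\partial_k\eta\,dy\Big|=\Big|\int x^iX_k(\eta\circ\varphi)\,d\nu\Big|=\Big|\int X^i_k\,\eta\circ\varphi\,d\nu\Big|\le C\|\eta\|_{L^1}.
\end{align*}
So $\varphi^{-1}$ is locally Lipschitz, and $\varphi$ is a chart. In this chart $\rho a^k=e_k+O(\varepsilon_1)$, and $\partial_k(\rho a^k)\in L^q_\loc$ by Lemma \ref{lem:structure}. The Euclidean Dirac operator $\sum_ke_k\partial_k$ is regular, as the Fourier transform shows. We apply Lemma \ref{lem:pert} to this operator, with $A^k$ equal to the coefficients $\rho a^k$ of $D$. In view of \eqref{eq:weak}, $D$ is regular near $p$.

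For the converse we shrink $W$ so that $D$ is regular on $W$. We call a real function $f\in H^1_\loc$ \emph{$\varphi$-harmonic} if $\sum_k\int X_kf\,X_k\eta\,d\nu=0$ for all $\eta\in H^1_c$. This is a uniformly elliptic equation in divergence form, so its solutions are continuous by Lemma \ref{lem:elliptic}.

\emph{Step 2: if $f$ is $\varphi$-harmonic, then so is $X_lf$.} Define the frozen coefficients
\begin{align*}
A^i:=J\sum_kX^i_ke_k.
\end{align*}
By \eqref{eq:piola} we have $\partial_iA^i=0$. Since $a^i=X^i_k\,c(d\varphi^k)$, we also have $|A^i-\rho a^i|\le C\varepsilon_1\le\varepsilon_0$. For $u:=\sum_ke_kX_kf$ and $\eta\in C_c^\infty$,
\begin{align*}
\int A^iu\,\partial_i\eta\,dx=\sum_{j,k}e_je_k\int X_kf\,X_j\eta\,d\nu=0.
\end{align*}
Here the terms with $j\ne k$ cancel by \eqref{eq:piola}, and those with $j=k$ sum to zero by the equation. Lemma \ref{lem:pert} gives $u\in H^1_\loc$, and hence $X_kf\in H^1_\loc$.

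We can now integrate by parts and obtain $X_jX_kf=X_kX_jf$ and $\sum_kX_kX_kf=0$ almost everywhere. Using \eqref{eq:piola} once more,
\begin{align*}
\sum_k\int X_k(X_lf)X_k\eta\,d\nu=\sum_k\int X_l(X_kf)X_k\eta\,d\nu=\sum_k\int X_k(X_kf)X_l\eta\,d\nu=0.
\end{align*}
By induction, $X^\alpha f$ is well defined and $\varphi$-harmonic for every multi-index $\alpha$. All these functions are locally Lipschitz, because their derivatives along the frame are locally bounded.

\emph{Step 3: Taylor expansion in $\varphi$.} If $f$ is $\varphi$-harmonic on $B_t(x)$, then Lemma \ref{lem:elliptic} for $X_kf$ and Caccioppoli's inequality for $f$ give
\begin{align*}
|X_kf(x)|\le Ct^{-n/2}\|\nabla f\|_{L^2(B_{t/2}(x))}\le Ct^{-1}\sup_{B_t(x)}|f|.
\end{align*}
Let $f$ be $\varphi$-harmonic with $|f|\le1$ on $B_{2s}(x_0)\subset W$. Iterating this estimate with $t=s/m$ yields $|X^\alpha f|\le(Cm/s)^m$ on $B_s(x_0)$ for $|\alpha|=m$. Put
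\begin{align*}
P_m(y):=\sum_{|\alpha|<m}\frac{X^\alpha f(x_0)}{\alpha!}\big(y-\varphi(x_0)\big)^\alpha,\qquad w:=f-P_m\circ\varphi.
\end{align*}
Since $X_k(P\circ\varphi)=(\partial_kP)\circ\varphi$, we have $X^\alpha w(x_0)=0$ for $|\alpha|<m$, and $X^\alpha w=X^\alpha f$ for $|\alpha|=m$. We use $|\nabla X^\alpha w|\le C\max_k|X_kX^\alpha w|$ and integrate $m$ times along almost every ray from $x_0$. By continuity, for all $x\in B_s(x_0)$,
\begin{align*}
|w(x)|\le\frac{(C|x-x_0|)^m}{m!}\Big(\frac{Cm}s\Big)^m\le\Big(\frac{C'|x-x_0|}{s}\Big)^m.
\end{align*}
So there is $\tau\in(0,1)$, independent of $f$, such that
\begin{align}\label{eq:taylor}
f=\lim_{m\to\infty}P_m\circ\varphi\qquad\text{on }B_{\tau s}(x_0).
\end{align}
In particular, for any $\varphi$-harmonic $f$, the closed set where all $X^\alpha f$ vanish is also open. Thus $\varphi$-harmonic functions have the unique continuation property.

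\emph{Step 4: injectivity.} Let $B_{4s}(p)\Subset W$, and let $\mathcal G$ be the Green function of the $\varphi$-harmonic equation on this ball. Suppose that $x_1\ne x_2$ lie in $B_{\tau s}(p)$ and $\varphi(x_1)=\varphi(x_2)$. For $3s<|y-p|<4s$, the function $\mathcal G(\cdot,y)$ is bounded and $\varphi$-harmonic on $B_{2s}(p)$. By \eqref{eq:taylor}, $\mathcal G(x_1,y)=\mathcal G(x_2,y)$.

The function $\mathcal G(x_1,\cdot)-\mathcal G(x_2,\cdot)$ is $\varphi$-harmonic on the connected set $B_{4s}(p)\setminus\{x_1,x_2\}$, and it vanishes on an open subset. So it vanishes identically. But it is unbounded near $x_1$, a contradiction.
\end{proof}

\section{Harmonic charts and proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Clearly (iii) implies (ii). If (ii) holds, a linear change of coordinates makes the $a^k(p)$ Clifford generators. Then Proposition \ref{prop:branch} with $\varphi=\mathrm{id}$ gives (i).

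Assume (i), and take $\theta^k,e_k,\varphi$ from Corollary \ref{cor:frame} on a small ball $B_r=B_r(p)$. Let $h^k\in\varphi^k+H^1_0(B_r)$ be harmonic. For $w:=h^k-\varphi^k$, the bounds \eqref{eq:frame} and the Poincar\'e inequality give
\begin{align*}
\E(w,w)=\int g(\theta^k-d\varphi^k,dw)\,d\mu+\int\partial_i(\rho g^{ij}\theta^k_j)\,w\,dx\le C\kappa(r)r^{n/2}\|\nabla w\|_{L^2}.
\end{align*}
Hence $u:=c(dh^k)$ satisfies $r^{-n/2}\|u-e_k\|_{L^2(B_r)}\le C\kappa(r)$.

We apply Lemma \ref{lem:scalar} with $\lambda=0$ and $f_0=0$. By \eqref{eq:sup}, $|u|\le C$ on $B_{r/2}$. By \eqref{eq:Eu}, the real and imaginary parts of the entries of $u-e_k$ solve scalar equations
\begin{align}\label{eq:entries}
\partial_i(\rho g^{ij}\partial_jv)=\partial_jR^j,\qquad|R^j|\le CV|u|.
\end{align}
Lemma \ref{lem:elliptic}(i) shows that $u$ is continuous and that $|u-e_k|\le C\kappa(r)$ on $B_{r/4}$. Thus $|dh^k-\theta^k|\le C\kappa(r)$ there. For $r$ small enough, $h=(h^1,\dots,h^n)$ satisfies the hypotheses of Proposition \ref{prop:branch}. So $h$ is a chart near $p$. In this chart, $a^k=c(dh^k)$, $g^{kl}=\re\langle a^k,a^l\rangle$ and $\rho$ are continuous.

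Now let $f$ be any harmonic function on an open subset of this chart. By Lemma \ref{lem:scalar}, $c(df)$ is locally bounded and its entries solve equations of the form \eqref{eq:entries}, now with continuous coefficients. Lemma \ref{lem:elliptic}(ii) gives $c(df)\in W^{1,q}_\loc$. For $f=h^k$ we obtain (iii).

The property $c(df)\in W^{1,q}_\loc$ does not depend on the chart. Since $\partial_kf=\re\langle\gamma_k,c(df)\rangle$, it follows that
\begin{align}\label{eq:W2q}
\text{harmonic functions belong to }W^{2,q}_\loc\text{ in every chart with }a^i\in W^{1,q}_\loc.
\end{align}
This proves the statement about transition maps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:metric}]
If $\Sing(D)=\emptyset$, Theorem \ref{thm:local} gives an atlas of class $W^{2,q}_\loc$ in which $g\in W^{1,q}_\loc$. Lemma \ref{lem:atlas} provides the smooth structure.

Conversely, let $g\in W^{1,q}_\loc$ in a compatible smooth structure. Take $S=\Lambda T^*M\otimes\C$, trivialized by orthonormal frames of class $W^{1,q}_\loc$, and $D=d+d^*$. Then \ref{D1} and \ref{D2} hold with $a^i\in W^{1,q}_\loc$. Lemma \ref{lem:structure} gives \ref{D3}, and Theorem \ref{thm:local} gives $\Sing(D)=\emptyset$.

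By \eqref{eq:W2q}, every such smooth structure is $C^1$-compatible with all Lipschitz charts having harmonic coordinate functions. These charts cover $M$ and depend only on $g$. Uniqueness follows because $C^1$-diffeomorphic smooth manifolds are diffeomorphic \cite[Chapter 2]{Hir}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sullivan}]
(a) Let $D$ be essentially self-adjoint. Suppose that $\psi\in L^2$ has compact support in a small ball $B_r$ and that $D\psi\in L^2$ weakly. Then $\psi$ lies in the domain of $D^*=\overline D$. So there are $\psi_k\in H^1_c$ with $\psi_k\to\psi$ and $D\psi_k\to D\psi$ in $L^2$. Choose $\chi\in C_c^\infty(B_r)$ equal to one on $\supp\psi$. By \eqref{eq:korn}, $(\chi\psi_k)$ is a Cauchy sequence in $H^1_0(B_r)$. Hence $\psi\in H^1$ and $\Sing(D)=\emptyset$. By Theorem \ref{thm:metric}, $M$ is smoothable.

Conversely, a smooth manifold has a complete smooth metric, and for such a metric $d+d^*$ is essentially self-adjoint \cite{Che}.

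(b) If $\Sing(D)=\emptyset$, the domain $\mathcal D$ of $D^*$ equals $H^1(M,S)$. Then $D$ is self-adjoint with compact resolvent, and hence Fredholm. In view of (a), it remains to show that $\Sing(D)=\emptyset$ if $D(H^1)$ has finite codimension $m$ in $L^2$.

In this case $\dim\ker D^*\le m$. The map $\mathcal D\to L^2/D(H^1)$ induced by $D^*$ has kernel $H^1+\ker D^*$. Thus $\dim(\mathcal D/H^1)\le2m$. Every neighborhood of a singular point supports an element of $\mathcal D\setminus H^1$. Such elements with disjoint supports are linearly independent modulo $H^1$. So $\Sing(D)$ is finite.

Therefore Corollary \ref{cor:frame} applies at every point $p$. For $r$ small enough, the resulting map $\varphi$ satisfies the hypotheses of Proposition \ref{prop:branch}, and it is locally injective on $B_r(p)\setminus\{p\}$. By Lemma \ref{lem:isolated}, it is injective near $p$ as well. Proposition \ref{prop:branch} gives $p\notin\Sing(D)$.
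\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cot}]
Let $\theta^k$ correspond to an oriented orthonormal Lipschitz frame of $E$. Then $c_k:=c(\theta^k)$ is Lipschitz. The fields $\rho a^i$ and $\rho a^{ij}$ are linear combinations of the $c_k$ and of the $c_kc_l$. Up to sign, their coefficients are the components of the wedge products of $n-1$ and $n-2$ of the $\theta^k$. Wedge products of flat forms are flat. Hence $\partial_i(\rho a^i)$ and $\partial_i(\rho a^{ij})$ are locally bounded, and \ref{D3} follows from Lemma \ref{lem:structure}.

The local operators $D_\alpha:=a^i\partial_i+\frac12\rho^{-1}\partial_i(\rho a^i)$ are symmetric. With a locally finite family of Lipschitz cut-off functions satisfying $\sum_\alpha\chi_\alpha^2=1$, the sum $\sum_\alpha\chi_\alpha D_\alpha\chi_\alpha$ is an associated operator. The description of the singular set is Proposition \ref{prop:branch}, applied to $\varphi_p$ and $e_k=c_k(p)$.
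\end{proof}

\appendix
\section{Auxiliary results}\label{sec:aux}

\subsection{Scalar elliptic estimates}

The first lemma is the local bound for De Giorgi classes \cite[Theorem 7.2]{Giu}.

\begin{lemma}\label{lem:DG}
Let $0\le v\in H^1_\loc(B_r)\cap L^2(B_r)$ and $l_0\ge0$. Suppose that for all $l>l_0$ and all $\chi\in C_c^\infty(B_r)$ with $0\le\chi\le1$,
\begin{align*}
\int|\nabla(\chi(v-l)_+)|^2dx\le C_0\int|\nabla\chi|^2(v-l)_+^2dx+C_0l^2r^{-2\delta}\big|\{v>l\}\cap\supp\chi\big|^{1-\frac2q}.
\end{align*}
Then $\|v\|_{L^\infty(B_{r/2})}\le C(n,q,C_0)\big(l_0+r^{-n/2}\|v\|_{L^2(B_r)}\big)$.
\end{lemma}

For the three parts of the next lemma see \cite[Theorems 8.17 and 8.24]{GT}, \cite[Section 7.1]{GM} and \cite{LSW}, respectively.

\begin{lemma}\label{lem:elliptic}
Let $(k^{ij})$ be real, symmetric, bounded, measurable and uniformly elliptic on $B_r$. Let $v\in H^1(B_r)$ solve $\partial_i(k^{ij}\partial_jv)=\partial_jR^j$ with $R\in L^q(B_r)$.
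\begin{enumerate}[label=(\roman*)]
\item $v$ is continuous, and $\sup_{B_{r/2}}|v|\le C\big(r^{-n/2}\|v\|_{L^2(B_r)}+r^\delta\|R\|_{L^q(B_r)}\big)$. Here $C$ depends only on $n$, $q$ and the ellipticity constants.
\item If the $k^{ij}$ are continuous, then $v\in W^{1,q}_\loc(B_r)$.
\item The operator has a symmetric Green function $\mathcal G$ on $B_r$. For each $y$, the function $\mathcal G(\cdot,y)$ is a continuous $H^1_\loc$-solution of the homogeneous equation on $B_r\setminus\{y\}$, and it tends to $+\infty$ at $y$.
\end{enumerate}
\end{lemma}

\subsection{Primitives, branch points and atlases}

\begin{lemma}\label{lem:poincare}
If $\theta$ is a bounded $1$-form on $B_r$ with $d\theta\in L^q$, then there is a Lipschitz function $f$ with $\|df-\theta\|_{L^\infty}\le C(n,q)r^\delta\|d\theta\|_{L^q}$.
\end{lemma}

\begin{proof}
The homotopy operator $T$ of \cite[Section 4]{IL} satisfies $\theta=dT\theta+Td\theta$ and $|T\omega(x)|\le C\int_{B_r}|\omega(y)||x-y|^{1-n}dy$. Take $f=T\theta$ and apply H\"older's inequality.
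\end{proof}

\begin{lemma}\label{lem:isolated}
Let $n\ge3$, and let $\varphi:B_r(p)\to\R^n$ be Lipschitz with $\det\nabla\varphi$ bounded below by a positive constant. If $\varphi$ is locally injective outside $p$, then it is injective near $p$.
\end{lemma}

\begin{proof}
The map is quasiregular and non-constant, so it is discrete and open by Reshetnyak's theorem. Hence $p$ has a connected open neighborhood $W$ which is mapped properly onto a ball $B$ around $\varphi(p)$, with $p$ the only preimage of the center \cite[Section I.4]{Ric}. Then $\varphi:W\setminus\{p\}\to B\setminus\{\varphi(p)\}$ is a covering. Its total space is connected and its base is simply connected, so it is injective.
\end{proof}

\begin{lemma}\label{lem:atlas}
An atlas with transition maps in $W^{2,q}_\loc$ is $W^{2,q}_\loc$-compatible with a smooth atlas.
\end{lemma}

\begin{proof}
We use the results of Whitney in \cite[Chapter 2]{Hir}. The atlas is of class $C^1$. So there is a $C^1$-diffeomorphism $F$ from $M$ onto a smooth submanifold $M'\subset\R^d$. Let $\pi$ be a smooth retraction from a neighborhood onto $M'$. By mollification in charts and a partition of unity, we approximate $F$ in the strong $C^1$-topology by a map $F'\in W^{2,q}_\loc$. Diffeomorphisms form an open set in this topology, so $\pi\circ F'$ is a $C^1$-diffeomorphism for $F'$ close to $F$. This map and its inverse are of class $W^{2,q}_\loc$. We use it to pull back the smooth atlas of $M'$.
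\end{proof}

\end{document}
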